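# Irreducibility of secant cones in a logarithmic range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\subset\mathbb P^r$ be smooth and nondegenerate, of dimension $m$ and codimension $c$. Lopez and Ran proved that the double locus of a generic projection $Y\to\mathbb P^{r-1}$ is irreducible if $2m-r\ge c-1$. We prove this for $2m-r\ge 4\log_2c+6$. Their threshold $\frac23$ for $m/r$ is thus lowered asymptotically to the optimal value $\frac12$.

---

When a smooth variety $Y\subset\mathbb P^r$ is projected from a generic point, one expects the double locus to be irreducible as soon as it has positive dimension. For surfaces in $\mathbb P^4$ this is a theorem of Franchetta, the Veronese surface being the only exception (see [GP, §5], where higher multiple loci are also discussed). Lopez and Ran [LR] proved irreducibility for $\dim Y>\frac23(r-1)$ and deduced a version of Zak's linear normality theorem. Bogomolov and De Oliveira [BD, Thm. 1.3] used their result to show that the tangent map has connected fibres in the same range. To our knowledge this is still the best published range.

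The projected Severi varieties lie on the boundary of that range and have reducible double locus, but there are only four of them. In this note we show that all exceptions lie within a logarithmic distance of $\dim Y=r/2$. We start, as [LR] do, from the ramification divisor of a Stein factorization. Instead of estimating the dimension of its contact loci, we extract from it a relation in $K$-theory, which the Barth–Larsen theorem turns into divisibility by a large power of $2$.

We work over $\mathbb C$ and keep the terminology of [LR]. Let $Y\subsetneq\mathbb P^r=\mathbb P(V)$ be irreducible, of dimension $m$ and codimension $c$, and put $\delta=2m+1-r$. Let $Y^{[2]}$ be the normalized blow-up of $Y\times Y$ along the diagonal. The secant lines form a $\mathbb P^1$-bundle $I$ over it, giving a diagram
$$\begin{matrix} I&\xrightarrow{\ f\ }&\mathbb P^r\\ \downarrow&&\\ Y^{[2]}.&&\end{matrix}$$
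The image of $f$ is the secant variety $\operatorname{Sec}(Y)$. One calls $Y$ *non-projectable* if $f$ is onto, and says that it has the *irreducible secant cone* (ISC) property if a generic fibre of $f$ is irreducible.

**Theorem 1.** *Let $Y\subsetneq\mathbb P^r$ be irreducible and nondegenerate. Put $b=\dim\operatorname{Sing}(Y)$, with $b=-1$ if $Y$ is smooth. If*
$$2m-r\ \ge\ 4\lfloor\log_2c\rfloor+b+7,$$
*then $Y$ is non-projectable and has the ISC property.*

This is a consequence of the following arithmetic restriction on the exceptions.

**Theorem 2.** *Let $Y\subset\mathbb P^r$ be smooth, irreducible and non-projectable, with $c\ge2$ and $2m-r\ge2$. Put $n=\lfloor(2m-r)/2\rfloor$. If $Y$ does not have the ISC property, there are integers $\mu,\kappa$ such that*
$$2\le2\mu\le c,\qquad 1\le\kappa\le c-1,\qquad 2^n\mid 8\mu\kappa(\kappa+1).$$

*Proof that Theorem 2 implies Theorem 1.* Only one of $\kappa,\kappa+1$ is even, so the conclusion of Theorem 2 gives $n\le2\lfloor\log_2c\rfloor+2$. Hence
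$$2m-r\le4\lfloor\log_2c\rfloor+5.$$
This settles the smooth non-projectable case, hypersurfaces being covered by [LR, Cor. 3].

Suppose that $Y$ is smooth and $s=\dim\operatorname{Sec}(Y)<r$. Project to $\mathbb P^s$ from a centre disjoint from $\operatorname{Sec}(Y)$. The image $Y'\cong Y$ is non-projectable and still satisfies the numerical hypothesis. Its secant map factors through $\operatorname{Sec}(Y)\to\mathbb P^s$, which has degree at least $2$ because $Y$ is nondegenerate. So $Y'$ fails to have the ISC property, a contradiction.

Now let $b\ge0$. Choose a generic linear space $A$ of codimension $b+1$ and a generic point $z\in A$. The smooth case applies to $Y\cap A\subset A$. In particular $z\in\operatorname{Sec}(Y)$, so $Y$ is non-projectable.

The fibre $F=f^{-1}(z)$ has pure dimension $\delta\ge b+1$ and maps finitely to the space $\mathbb P^{r-1}$ of lines through $z$. Let $F^\circ\subset F$ be the dense open set of pairs of distinct smooth points that lie on just one component of $F$. Every component of $F^\circ$ contains pairs whose line lies in $A$. All such pairs together form an open subset of the irreducible secant fibre of $Y\cap A$ over $z$. The components of $F^\circ$ are disjoint, so there is only one. ∎

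For smooth varieties we obtain the applications of [LR] and [BD] in the new range.

**Corollary 3.** *Let $Y\subsetneq\mathbb P^r$ be smooth, irreducible and nondegenerate, with*
$$m\ \ge\ \frac r2+2\lfloor\log_2c\rfloor+3.$$

1. *The double locus in $Y$ of the projection from $z\notin Y$ is connected, and it is irreducible for generic $z$.*
2. *For generic $z$, the locus of $x\in Y$ whose embedded tangent space contains $z$ is nonempty and irreducible.*
3. *$Y$ is linearly normal.*

*Proof.* The double locus is the image of $F=f^{-1}(z)$ under the first projection. So the first assertion follows from Theorem 1 and Zariski's connectedness theorem.

For generic $z$, the fibre $F$ is smooth and irreducible of dimension at least $2$. The tangent lines form a smooth divisor on it, which is ample by formula (1) below, hence irreducible. This gives the second assertion.

If $Y$ were an isomorphic projection of a nondegenerate $Y'\subset\mathbb P^{r+1}$, then $f$ would factor through the finite map $\operatorname{Sec}(Y')\to\mathbb P^r$, of degree at least $2$. This contradicts the ISC property. ∎

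*Remarks.* 1. For smooth varieties the bound of [LR] reads $m\ge3c-2$, while ours reads $m\ge c+4\lfloor\log_2c\rfloor+6$. Ours is better for every $c\ge24$. For example, in codimension $1000$ the required dimension drops from $2998$ to $1042$.

2. The coefficient $\frac12$ in Corollary 3 cannot be lowered. The Grassmannian of lines in $\mathbb P^d$, $d\ge5$, has a proper secant variety of dimension $2m-3$. Its generic projection to $\mathbb P^{2m-3}$ therefore fails to have the ISC property. The coefficient of $b$ in Theorem 1 cannot be lowered either. The projected Severi variety $Y^{16}\subset\mathbb P^{25}$ and the cones over it are exceptions with $c=9$ and $2m-r=b+8$.

3. The best conceivable uniform hypothesis for smooth $Y$ is thus $2m-r\ge8$. We have not been able to remove the logarithm. Sufficiency of $2m-r\ge8$ would imply that a smooth nondegenerate projectable variety has secant defect at most $8$, answering a question raised in [LV].

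4. Powers of $2$ are known to appear in the study of special secant defective varieties. They come from Clifford modules in Landsberg [La], from lines on varieties with quadratic entry loci in Russo [Ru], and from the $K$-theory of those quadrics in Nash [N]. These works suggested the use of $K$-theory here, where nothing is assumed about the entry loci.

It remains to prove Theorem 2. Besides Terracini's lemma and purity of the branch locus, we use the following three results.

* **Zak** [Z, Ch. I]. A hyperplane is tangent to a smooth nondegenerate $Y$ along a set of dimension at most $c-1$.
* **Barth–Larsen** [Lar]. For smooth $Y$, the restriction $H^i(\mathbb P^r,\mathbb Z)\to H^i(Y,\mathbb Z)$ is bijective for $i\le2m-r$.
* **Atiyah–Hirzebruch** [AH, §2]. The topological $K$-ring of a finite complex has a multiplicative filtration $K=K_0\supset K_2\supset\cdots$ in which $K_{2j}/K_{2j+2}$ is a subquotient of $H^{2j}(-,\mathbb Z)$. For line bundles $L_i$, the product $\prod_{i=1}^j(1-[L_i^{-1}])$ lies in $K_{2j}$ and is represented by $\prod c_1(L_i)$. The Chern character maps $K_{2j}$ into $H^{\ge2j}$.

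*Proof of Theorem 2.* The variety $X=Y^{[2]}$ is now smooth. Let $E$ be its exceptional divisor, $p_1,p_2$ its projections to $Y$, and $\iota$ the involution exchanging them. Write $I=\mathbb P(\mathcal S)$, where $\mathcal S\subset V\otimes\mathcal O_X$ has rank two, and let $I_D$ denote the part of $I$ over a subvariety $D\subset X$. Let $h_1,h_2,\zeta$ be the pull-backs of the hyperplane class by $p_1,p_2,f$. We use the same letter for a point and for a vector representing it, and we write $\hat T_x\subset V$ for the affine tangent space to $Y$ at $x$.

*Step 1: line bundles and $K$-classes on $I$.* Put $\mathcal Q=\mathcal S/\mathcal O(-\zeta)$. Over $\mathbb P^r\setminus Y$, each subbundle $\mathcal O(-h_i)\subset\mathcal S$ maps isomorphically to $\mathcal Q$. The coordinates of $x\wedge y$ generate the ideal of the diagonal, so $\det\mathcal S=\mathcal O(-h_1-h_2+E)$. Therefore
$$\mathcal O(-h_1)\cong\mathcal O(-h_2)\cong\mathcal Q,\qquad \mathcal O(-E)\cong\mathcal Q(\zeta)\qquad\text{on }f^{-1}(\mathbb P^r\setminus Y).\tag1$$

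For $z\notin Y$, the fibre $F_z=f^{-1}(z)$ maps finitely to $\mathbb P(V/z)$, and $\mathcal O(1)$ pulls back to $\mathcal Q^{-1}$. Thus $\mathcal Q^{-1}$ and $\mathcal O(E)$ are ample on $F_z$. It follows that $I_E$ meets every positive-dimensional closed subvariety of $F_z$. As $\dim F_z\ge\delta>0$, we get $f(I_E)=\mathbb P^r$.

By Barth–Larsen and the Künneth, blow-up and projective bundle formulas, $H^{2j}(I,\mathbb Z)$ is spanned by monomials in $h_1,h_2,E,\zeta$ for $j\le n$. Similarly $H^1(X,\mathbb Z)=0$, and $\operatorname{Pic}X$ is freely generated by $h_1,h_2,E$.

Write $a\approx a'$ if two $K$-classes have the same Chern character in $H^{\le2n}$. Subtracting monomials successively along the Atiyah–Hirzebruch filtration, we find that every $a\in K(I)$ satisfies
$$a\approx\text{an integer polynomial in }[\mathcal O(-h_1)],\ [\mathcal O(-h_2)],\ [\mathcal O(-E)],\ [\mathcal O(-\zeta)].\tag2$$

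*Step 2: the ramification divisor.* This step follows [LR]. A generic fibre of $f$ is smooth and reducible, so the finite map $g$ in the Stein factorization $I\to Z\xrightarrow{g}\mathbb P^r$ has degree greater than one. Since $Z$ is normal and $\mathbb P^r$ is simply connected, purity shows that $g$ ramifies along a divisor. Hence there is a prime divisor $R\subset I$ such that $B=f(R)$ is a hypersurface and $f^*B$ is multiple along $R$.

We have $R\ne I_E$ by Step 1, and $B\not\subset Y$ because $c\ge2$. A generic point of $R$ is therefore a triple $(x,y,z)$ of distinct collinear points. The image of $df$ there is the tangent space of $B$, so Terracini's lemma gives
$$\hat T_x+\hat T_y=\hat T_zB.\tag3$$
For a generic pair in $X$ the left side equals $V$. Thus $R$ does not dominate $X$, and $R=I_D$ for a prime divisor $D\ne E$.

*Step 3: the class of $D$.* We claim that
$$\iota D=D,\qquad D\sim\mu(h_1+h_2-2E),\qquad 2\le2\mu\le c.\tag4$$

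Write $D\sim a_1h_1+a_2h_2-a_3E$. A generic fibre of $f$ misses $I_D$, so (1) forces $a_3=a_1+a_2$. By (1) again, $\mathcal O(D)$ and $\mathcal O(\iota D)$ are trivial on $F_z$ for every $z\notin Y$.

Take a generic $z\in B$ and a component $\Gamma$ of $I_D\cap F_z$. It has dimension $\delta$, so it meets $I_E$. The points of $I_E$ are fixed by $\iota$, so $\Gamma$ meets $I_{\iota D}$. The equation of $I_{\iota D}$ restricts to a constant on $\Gamma$, whence $\Gamma\subset I_{\iota D}$. This proves $\iota D=D$, and consequently $a_1=a_2=:\mu$. The image of $D$ in $Y\times Y$ is a nonzero effective divisor of class $\mu(h_1+h_2)$. So $\mu\ge1$, and $D$ dominates both factors.

For the upper bound, note that the natural map $p_1^*\hat T\to p_2^*(V/\hat T)$ vanishes on $E$. It therefore defines
$$\psi:p_1^*\hat T\longrightarrow p_2^*(V/\hat T)(-E).$$
At a point $[v]$ of the fibre $E_x\cong\mathbb P^{m-1}$, this is, up to sign, the map $II_x(v,\cdot)$ given by the second fundamental form of $Y$. The differential of the tangent map $(x,v)\mapsto v$, $v\in\hat T_x$, has the same cokernel as $II_x(v,\cdot)$. Since $f(I_E)=\mathbb P^r$, generic smoothness shows that $\psi$ is onto at a generic point of $E$.

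Trivialize $\hat T$ and $V/\hat T$ near a generic $x$. Some $c\times c$ minor of $\psi$ then restricts to a nonzero form of degree $c$ on $E_x$. By (3) this minor vanishes on $D$, and $D|_{E_x}$ has degree $2\mu$. This proves (4).

*Step 4: the dual variety of $B$.* Let $W\subset\mathbb P(V^*)$ be the dual variety of $B$, and let $k=\dim W$. At a smooth point $\xi\in W$ put
$$T=\hat T_\xi W/\mathbb C\xi,\qquad\Lambda_\xi=(\hat T_\xi W)^\perp\subset V.$$
The second fundamental form of $W$ assigns to each $w\in\Lambda_\xi$ a symmetric bilinear form $q_w$ on $T$, depending linearly on $w$. Consider an arc $(\xi(s),w(s))$ with $w(s)\in\Lambda_{\xi(s)}$. Differentiating $\langle w(s),\eta(s)\rangle=0$, where $\eta(s)\in\hat T_{\xi(s)}W$, gives
$$q_w(\dot\xi,\eta)=-\langle\dot w,\eta\rangle\qquad(\eta\in\hat T_\xi W).\tag5$$

Let $z\in B$ be generic, with tangent hyperplane $\xi$. Then $z\in\Lambda_\xi$ by biduality, and *$q_z$ is nondegenerate*. Indeed, by (5) a vector $\eta$ in its kernel annihilates $\hat T_zB=\xi^\perp$, so it is zero in $T$.

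By (3), the rule $(x,y)\mapsto\hat T_x+\hat T_y$ defines a dominant rational map $\rho:D\dashrightarrow W$. For generic $(x,y)\in D$, the line through $x,y$ lies in $\mathbb P(\Lambda_\xi)$, where $\xi=\rho(x,y)$. Since $\iota D=D$, the kernels of $q_x$ and $q_y$ have a common dimension, which we call $\kappa$. They meet only in $0$, because a generic linear combination of $q_x$ and $q_y$ is nondegenerate.

The tangent space of $D$ is a hyperplane in $T_xY\oplus T_yY$. Its vectors of the forms $(0,\dot y)$ and $(\dot x,0)$ therefore span a subspace of codimension at most one in it. By (5), the surjection $d\rho$ sends these two kinds of vectors into $\ker q_x$ and $\ker q_y$ respectively. Hence
$$k=2\kappa\qquad\text{or}\qquad k=2\kappa+1.\tag6$$

As $D$ dominates $Y$, formula (5) also shows that $\ker q_x\subset\hat T_x^\perp/\mathbb C\xi$. Thus $\kappa\le c-1$.

If $\kappa=0$, a generic fibre $\rho^{-1}(\xi)$ has dimension at least $2m-2$. It consists of pairs of points at which $\xi$ is tangent to $Y$. Zak's theorem then gives $m-1\le c-1$, contrary to $m-c=2m-r\ge2$. So $\kappa\ge1$.

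*Step 5: a relation among coherent sheaves.* The quotient $\bar X=X/\iota$ is the Hilbert scheme of length two subschemes of $Y$, and the double cover $\pi:X\to\bar X$ is its universal family. The objects $\mathcal S,I,f,\mathcal Q$ descend to $\bar X$. Since $\iota D=D$ and $D\neq E$, the divisor $D$ is the scheme-theoretic preimage of a prime divisor of $\bar X$.

Choose a dense open set $U\subset B\setminus Y$ of smooth points $z$ for which $\xi$ is a smooth point of $W$ and $q_z$ is nondegenerate. After shrinking $U$, we may represent $z$ and $\xi$ by regular vector-valued functions and trivialize the bundle with fibres $T$. Put
$$P=I_D\cap f^{-1}(U),\qquad\bar P=P/\iota.$$
Both are integral, and $\pi:P\to\bar P$ is finite and flat of degree two. Let $G(-)$ denote the Grothendieck group of coherent sheaves, and put $N=4\kappa(\kappa+1)$. We claim that
$$N[\mathcal O_{\bar P}]=\pi_*\alpha\qquad\text{for some }\alpha\in G(P).\tag7$$

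A point of $\bar P$ determines a line through $z$ together with a length two subscheme avoiding $z$. Completing the square in the equation of this subscheme gives a canonical splitting $\mathcal S=\mathcal O z\oplus\mathcal Q$. For a local generator $w$ of $\mathcal Q$, the cover then takes the form
$$P=\{w+\tau z:\ \tau^2=\beta\},$$
with $\beta$ a local function on $\bar P$. Rescaling $w$ rescales $\tau$ by the same factor, so
$$\pi_*\mathcal O_P=\mathcal O_{\bar P}\oplus\mathcal Q.\tag8$$

The inclusion $\mathcal S\subset\Lambda_\xi$ holds generically on $\bar P$, hence everywhere. We can therefore form the regular $k\times k$ matrix
$$J=q_z^{-1}q_w.$$
It is self-adjoint for $q_z$, and it rescales with $w$ just as $\tau$ does. At a generic point we have $x,y=w\pm\tau z$ with $\tau\ne0$. By Step 4, $J$ has there two eigenspaces of dimension $\kappa$, with eigenvalues $\pm\tau$.

If $k=2\kappa$, then $J^2=\beta$ generically, hence everywhere. Letting $\tau$ act by $J$ makes $\mathcal O_{\bar P}^{\,k}$ a $\pi_*\mathcal O_P$-module, that is, a direct image from $P$. Since $k$ divides $N$, claim (7) follows.

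If $k=2\kappa+1$, the remaining eigenvalue is $\tau_0=\operatorname{tr}J$. Over the closed subscheme $\Delta=\{\tau_0^2=\beta\}$, the cover $\pi$ has the section $\tau=\tau_0$. This has two consequences. First, $\Delta\ne\bar P$, because $P$ is integral. Second, the image of $G(\Delta)$ in $G(\bar P)$ lies in $\pi_*G(P)$. Coherent sheaves on open subsets of $P$ extend to $P$, so by the localization sequence it suffices to prove (7) over $\bar P\setminus\Delta$.

On that open set consider
$$\Pi=\frac{J^2-\beta}{\tau_0^2-\beta}.$$
This matrix does not depend on $w$, and generically it is the projector onto the $\tau_0$-eigenline. It is therefore everywhere a self-adjoint idempotent of rank one. We obtain an orthogonal decomposition
$$\mathcal O^k=\mathcal L\oplus\mathcal A,\qquad\mathcal L=\operatorname{im}\Pi,\quad\mathcal A=\ker\Pi.$$
The form $q_z$ trivializes $\mathcal L^{\otimes2}$. The matrix $J$ preserves $\mathcal A$ and satisfies $J^2=\beta$ on it, so $\mathcal A$ and $\mathcal L\otimes\mathcal A$ are direct images under $\pi$. Since
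$$N=k^2-1=(k+[\mathcal L])(k-[\mathcal L])=k[\mathcal A]+[\mathcal L\otimes\mathcal A],$$
claim (7) holds in this case too.

*Step 6: divisibility.* Extend $\alpha$ to a class in $G(I_D)$, and set
$$u=1-[\mathcal Q],\qquad\gamma=(2-u)\alpha-N[\mathcal O_{I_D}].$$
By (7), (8) and the projection formula, $\pi_*\gamma$ restricts to zero on $\bar P$. It is therefore a combination of sheaves supported over $B\setminus U$.

Choose a generic line $\ell\subset\mathbb P^r$. It misses $Y$ and $B\setminus U$, and $M=f^{-1}(\ell)$ is smooth of dimension $\delta+1$. The pull-back of the Koszul complex of $\ell$ resolves $\mathcal O_M$. This complex descends to $I/\iota$ and is exact over $B\setminus U$, so its class annihilates $\pi_*\gamma$. Regarding $\alpha$ and $\gamma$ as elements of $G(I)=K(I)$, we obtain from the projection formula
$$\chi\bigl(M,\ \gamma|_M\cdot u^i\bigr)=0\qquad\text{for all }i\ge0.\tag9$$

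On $M$, put $\varepsilon=1-[\mathcal O(-\zeta)]$ and $h=c_1(\mathcal Q^{-1})$. Then $\varepsilon^2=0$, $\operatorname{ch}\varepsilon=\zeta$, and $\operatorname{ch}u=h+\cdots$. By (1) and (2),
$$\alpha|_M\approx A_0(u)+\varepsilon A_1(u)$$
for some polynomials $A_0,A_1$ *with integer coefficients*.

Let $F$ be a generic fibre of $M\to\ell$. It misses $I_D$, so both $\alpha$ and $\varepsilon$ restrict to zero on it. Moreover $h^j|_F\ne0$ in rational cohomology for $j\le\delta$. Hence $A_0$ is divisible by $u^{n+1}$ and may be dropped.

By (1) and (4) we have $\mathcal O(D)|_M=\mathcal O(2\mu\zeta)$, so $[\mathcal O_{I_D}]|_M=2\mu\varepsilon$. Thus
$$\gamma|_M\approx\varepsilon\,C(u),\qquad C(u)=(2-u)A_1(u)-2\mu N.$$

Suppose that $C$ has lowest nonzero term $C_su^s$ with $s<n$. Then $\operatorname{ch}(\gamma|_M)$ begins with $C_s\zeta h^s$, and Riemann–Roch gives
$$\chi\bigl(M,\ \gamma|_M\cdot u^{\delta-s}\bigr)=C_s\int_Fh^\delta\ne0.$$
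This contradicts (9). Consequently
$$(2-u)A_1(u)\equiv2\mu N\pmod{u^n}$$
in the polynomial ring $\mathbb Z[u]$. Setting $u=2$, we conclude that $2^n$ divides $2\mu N=8\mu\kappa(\kappa+1)$. The bounds on $\mu$ and $\kappa$ were proved in Steps 3 and 4. ∎

*Example.* Let $Y\subset\mathbb P^{25}$ be the generic projection of the $16$-dimensional Severi variety, so that $c=9$ and $n=3$. Here $Z$ is the secant cubic in $\mathbb P^{26}$. The divisor $D$ is defined by the bilinear form of the polar quadric of the centre of projection, so $\mu=1$. The variety $W$ is a hyperplane section of the dual Severi variety, so $k=15$ and $\kappa=7$. In particular, the odd case of (6) does occur.
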